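\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{question}[prop]{Question}
\newtheorem{notation}[prop]{Notation}
\newtheorem{convention}[prop]{Convention}
\newtheorem{remark}[prop]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}\def\cJ{\mathcal J}\def\cL{\mathcal L}
\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\tL{\widetilde L}\def\del{\partial}

\title{Lagrangian embeddability is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that for each $n\geq 4$, no algorithm decides whether a closed $n$-manifold admits a Lagrangian embedding in $\CC^n$. The embeddings we need come from Polterovich surgery. For the obstruction, we extend a theorem of Fukaya and Irie from aspherical Lagrangians to those whose universal cover has homology only in even degrees.
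\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which closed manifolds are Lagrangian submanifolds of $\CC^n$? We show that from dimension four on, this classical problem has no effective solution.

Since Gromov's work we have known that a closed Lagrangian in $\CC^n$ has positive first Betti number~\cite{gromov}. For $n=2$ there is a complete list: the torus, and the non-orientable surfaces whose Euler characteristic is a negative multiple of four~\cite{givental,shevchishin,nemirovski}. For $n=3$, Fukaya and Irie showed that the prime orientable examples are exactly the products $S^1\times\Sigma$~\cite{fukaya,irie}. Further restrictions, in all dimensions, appear in~\cite{damian,evans-kedra,li-maslov,li-loops}.

There is also much flexibility. By combining an $h$-principle with Polterovich surgery, Ekholm, Eliashberg, Murphy and Smith embedded $Y\#(S^1\times S^2)$ in $\CC^3$ for every closed orientable $3$-manifold $Y$~\cite{eems}.

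\begin{remark}
Undecidability is known for some smooth immersion and embedding problems~\cite{manin-weinberger}, and for recognizing Liouville manifolds~\cite{seidel}. Markov's theorem~\cite{markov} says that closed manifolds of dimension at least four cannot be classified by an algorithm. These results do not answer our question, since a property may be decidable on a class that cannot be classified. Gromov's condition is an example.
\end{remark}

We play the rigid and the flexible phenomena against each other:

\begin{theorem}\label{theorem.main}
Fix $n\geq4$. There are integers $p,q\geq 1$, a finitely presented group $U$ with unsolvable word problem, and an algorithm which assigns to each word $w$ in the generators of $U$ a closed, connected, stably parallelizable $n$-manifold $L_w$, such that:
\begin{enumerate}
\item If $w=1$ in $U$, then $L_w$ is diffeomorphic to
\[
\#^p(S^1\times S^{n-1})\ \#\ \#^q(S^2\times S^{n-2}),
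\]
and it admits a Lagrangian embedding in $\CC^n$.
\item If $w\neq1$ in $U$, then no closed Lagrangian submanifold of $\CC^n$ is homotopy equivalent to $L_w$.
\end{enumerate}
\end{theorem}

No monotonicity or Maslov class hypothesis is imposed on the Lagrangians in (2).

\begin{corollary}
For each $n\geq4$, no algorithm decides whether a closed smooth $n$-manifold admits a Lagrangian embedding in $\CC^n$. Nor does any algorithm decide whether it is homeomorphic, or homotopy equivalent, to a closed Lagrangian submanifold of $\CC^n$.
\end{corollary}

\begin{proof}
Applied to $L_w$, any such algorithm would solve the word problem in $U$.
\end{proof}

The most delicate dimension is four. Markov's method identifies a $4$-manifold only in the presence of $S^2\times S^2$ summands. The manifolds we must exclude then have $b_2>0$, so their Floer theory may be obstructed by disks of Maslov index zero. They also have $\pi_2\neq0$, so passing to the universal cover does not remove the difficulty. We overcome it with the following result. For $a\in H_1(L;\ZZ)$, let $\RR[\pi]_a$ be the span of those elements of $\pi=\pi_1L$ with homology class $a$. The group $\pi$ acts on $\RR[\pi]_a$ by conjugation.

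\begin{theorem}\label{theorem.even}
Let $L\subset\CC^n$ be a closed, connected, oriented, spin Lagrangian. Assume that the universal cover $\tL$ has no real homology in odd degrees. Then there is a class $a\in H_1(L;\ZZ)$ of positive symplectic area and a non-zero $\pi$-equivariant linear map
\[
H_{2-\mu(a)}(\tL;\RR)\to\RR[\pi]_a ,
\]
where $\mu$ is the Maslov class.
\end{theorem}

\begin{remark}
Let us place the ingredients in the literature.
\begin{enumerate}
\item For aspherical $L$, Theorem~\ref{theorem.even} produces a finite conjugacy class of Maslov index two, as in~\cite{fukaya,irie}. Our analytic input is Irie's chain-level theorem, which rests on the theory of Kuranishi structures.
\item Floer theory on the universal cover is due to Damian~\cite{damian} in the monotone case. See~\cite{abouzaid} for local systems of infinite rank. The inductive construction of bounding cochains is that of~\cite{fooo}.
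\item The closest recent work is by Li, who deforms chains on the based loop space. Li proves that a spin Lagrangian with $\pi_2=0$ has non-zero Maslov class~\cite{li-maslov}, and obtains restrictions on fundamental groups which exclude non-trivial connected sums of aspherical spin manifolds in even dimensions~\cite{li-loops}. In our even-dimensional examples the obstruction groups are non-zero, and we show that the obstruction classes vanish because they are central.
\item Our groups are a variant of those of Rabin~\cite{rabin}, and the passage from presentations to manifolds follows Markov~\cite{markov}.
\end{enumerate}
\end{remark}

\begin{remark}
We do not settle the case $n=3$. See Section~\ref{section.three}.
\end{remark}

\subsection{Notation and conventions}

\begin{notation}
Homology has real coefficients unless we say otherwise. We write $[h]$ for the class of a group element $h$ in integral first homology. For a Lagrangian $L\subset\CC^n$, we identify $H_1(L;\ZZ)$ with $H_2(\CC^n,L;\ZZ)$ and write $\omega(a)$ for the area of $a$. If $L$ is oriented, $\mu(a)$ is even.
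\end{notation}

\begin{convention}
In an identity between operations, $\pm$ denotes a sign depending only on the parities of the degrees of the inputs. We will never need its value.
\end{convention}

\section{Geometric preliminaries}

We recall how a group presentation determines a closed manifold. From now on $n\geq4$, except in Sections~\ref{section.string} and~\ref{section.obstructions}, where $n$ is arbitrary until Section~\ref{section.proof}.

\subsection{Thickenings}

\begin{notation}
Let $P$ be a finite presentation and $K(P)$ its presentation $2$-complex. Start with an oriented $(n+1)$-dimensional $1$-handlebody having one $1$-handle for each generator, and give it a spin structure. For each relator, attach a $2$-handle along a circle representing it, using the unique framing for which the spin structure extends. Call the result $W(P)$, and put $L(P)=\del W(P)$.
\end{notation}

\begin{remark}
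Homotopic links in an $n$-manifold are isotopic, and twisting the $1$-handles permutes the spin structures transitively. So $W(P)$ is well defined up to diffeomorphism, and a handle decomposition or smooth triangulation of $L(P)$ can be computed from $P$.

Since $W(P)$ is spin and homotopy equivalent to $K(P)$, it is parallelizable. Hence $L(P)$ is stably parallelizable. The dual handles have index at least $n-1\geq3$, so $L(P)$ is connected and $\pi_1L(P)$ is the group presented by $P$.
\end{remark}

\begin{lemma}\label{lemma.moves}
Suppose $P$ can be transformed by the following moves into a presentation whose relators are $q$ empty words together with all but $p$ of the generators, each occurring once:
\begin{enumerate}
\item Conjugate or invert a relator.
\item Replace a relator by a word that is equal to it modulo the normal closure of the other relators.
\end{enumerate}
Then $L(P)\cong\#^p(S^1\times S^{n-1})\,\#\,\#^q(S^2\times S^{n-2})$.
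\end{lemma}

\begin{proof}
The moves are realized by isotopies of attaching circles and by handle slides. After performing them, cancel each $2$-handle attached along a generator against the corresponding $1$-handle. There remain $p$ one-handles, and $q$ two-handles attached along an unlink in a ball. Each of the latter contributes a $D^{n-1}$-bundle over $S^2$ as a boundary summand. These bundles are trivial because $W(P)$ is spin.
\end{proof}

\subsection{The universal cover}

\begin{lemma}\label{lemma.cover}
Suppose that $K(P)$ is aspherical and that its fundamental group $G$ has one end. Put $L=L(P)$. Then the reduced homology of $\tL$ is concentrated in degree $n-2$, and for every $\RR[G]$-module $V$,
\[
\Hom_G(H_{n-2}(\tL),V)\cong H_2(G;V).
\]
\end{lemma}

\begin{proof}
Let $C_2\to C_1\to C_0$ be the cellular chain complex of the universal cover of $K(P)$, and let $C^i=\Hom_G(C_i,\RR[G])$. The universal cover $\widetilde W$ of $W(P)$ is contractible, so Poincar\'e duality gives
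\[
\widetilde H_{j}(\tL)\cong H_{j+1}(\widetilde W,\tL)\cong H^{n-j}(G;\RR[G]).
\]
Here we pass between left and right modules by inversion in $G$. Since $G$ has one end, $H^i(G;\RR[G])=0$ for $i=0,1$. This proves the first claim and identifies $H_{n-2}(\tL)$ with the cokernel of $C^1\to C^2$. The $C_i$ are finitely generated and free. Applying $\Hom_G(-,V)$ therefore gives the kernel of $V\otimes_GC_2\to V\otimes_GC_1$, which is $H_2(G;V)$.
\end{proof}

\section{String topology preliminaries}\label{section.string}

In this section $L\subset\CC^n$ is a closed, connected, oriented, spin Lagrangian, and $\pi=\pi_1L$.

\subsection{Irie's theorem}

We recall the setting of~\cite[Section 4]{irie}. Let $\cL_{k+1}(a)$ be the space of Moore loops in class $a$ with $k+1$ marked points. Its points are cyclically composable strings of paths $(\Gamma_0,\ldots,\Gamma_k)$, and $\ev_i$ records the initial point of $\Gamma_i$.

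The complex of de Rham chains $C_*(\cL_{k+1}(a))$ is spanned by triples $(V,\varphi,\eta)$. Here $V$ is an oriented manifold, $\varphi:V\to\cL_{k+1}(a)$ is a smooth family such that $\ev_0\circ\varphi$ is a submersion, and $\eta$ is a compactly supported form on $V$. The degree of the triple is $\dim V-\deg\eta$. Triples related by integration along the fibers of a submersion are identified.

Taking fiber products over $L$ and concatenating paths makes
\[
\cO(k)=\bigoplus_a C_{*+n}(\cL_{k+1}(a))
\]
a non-symmetric dg operad. As for any such operad, formal sums of operations carry a Gerstenhaber bracket. We use sums $x=\sum_{a,k}x(a,k)$ in which only finitely many classes $a$ occur below any given area.

\begin{theorem}[{\cite[Section 5]{irie}}]\label{theorem.irie}
There exist $\epsilon>0$ and sums $x,y,z$ whose components in $C_*(\cL_{k+1}(a))$ have degrees $n+\mu(a)+k-2$, $n+\mu(a)+k+1$, and $n+\mu(a)+k$, respectively, such that:
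\begin{enumerate}
\item $\del x-\frac12[x,x]=0$ and $\del y-[x,y]=z$.
\item $x(a,k)=0$ unless $\omega(a)\geq\epsilon$, or $a=0$ and $k\geq2$.
\item $z(a,k)=0$ unless $\omega(a)\geq\epsilon$ or $a=0$.
\item $x(0,2)$ and $z(0,0)$ are cycles. Up to sign, each is homologous to the fundamental cycle of constant loops.
\end{enumerate}
\end{theorem}

\subsection{Forms with coefficients from the universal cover}

\begin{notation}
Let $M$ be the local system whose fiber at a point of $L$ has as a basis the fiber of $\tL$ over that point. An endomorphism of a fiber of $M$ can be written uniquely as
\[
\xi\mapsto c(\xi)\cdot\xi,\qquad c(\xi)\in\RR[\pi],
\]
where $\xi$ runs through the basis and $\pi$ acts by deck transformations. Let $E(a)\subset\End M$ be the local system defined by requiring $c$ to take values in $\RR[\pi]_a$. We put
\[
\cA(a)=\Omega^*(L;E(a)).
\]
Locally, its elements are finite sums of forms tensored with flat sections. For $h\in\pi$, let $\delta_h\in\cA([h])$ be the flat section with $c\equiv h$.
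\end{notation}

Composition takes $E(a)\otimes E(a')$ to $E(a+a')$, and transport around a loop in class $a$ lies in $E(a)$. Moreover $E(a)$ is the direct image of the constant sheaf $\RR[\pi]_a$ on $\tL$. Hence
\begin{equation}\label{eqn.cohomology}
H^j(\cA(a))\cong\Hom_\RR(H_j(\tL),\RR[\pi]_a).
\end{equation}

\begin{lemma}\label{lemma.central}
A class in $H^j(\cA(a))$ commutes with every $\delta_h$ if and only if the corresponding map $H_j(\tL)\to\RR[\pi]_a$ is equivariant.
\end{lemma}

\begin{proof}
If $f$ corresponds to $c$, then
\begin{equation}\label{eqn.actions}
\delta_h\circ f\ \text{ corresponds to }\ hc,
\qquad
f\circ\delta_h\ \text{ corresponds to }\ (h^*c)h.
\end{equation}
So a class $\phi$ commutes with $\delta_h$ exactly when $\phi(h_*\sigma)=h\phi(\sigma)h^{-1}$ for all $\sigma\in H_j(\tL)$.
\end{proof}

\begin{lemma}\label{lemma.action}
The complex $\bigoplus_a\cA(a)$, with differential $\del=\pm d$, is an algebra over $\cO$. A chain $(V,\varphi,\eta)$ acts by
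\begin{equation}\label{eqn.action}
(\alpha_1,\ldots,\alpha_k)\mapsto
\pm(\ev_0)_!\big(\eta\wedge
T_k\circ\ev_k^*\alpha_k\circ\cdots\circ T_1\circ\ev_1^*\alpha_1\circ T_0\big),
\end{equation}
where $T_i$ is parallel transport in $M$ along $\Gamma_i$. The class of the output is the sum of the classes of the chain and of the inputs.
\end{lemma}

\begin{proof}
We arrange for the signs to be inherited from $\cO$. In the definition of $\cO$, replace a path between two points of $L$ by a linear map between the fibers of $M$ at those points, and replace concatenation by composition. Sets of linear maps are given the discrete topology, so the space of marked loops is replaced by a covering space of $L^{k+1}$.

The operad identities for $\cO$ use only that concatenation is associative and compatible with evaluation, together with the orientation conventions for fiber products. So the same formulas define a dg operad $\cP$. Parallel transport defines a morphism $\cO\to\cP$. The arity zero part of an operad is an algebra over it, so $\cP(0)$ is an $\cO$-algebra.

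By fiber integration and partitions of unity, $\cP(0)$ is spanned by triples $(V,f,\eta)$ in which $V\subset L$ is open and $f$ is a flat section of $\End M$ over $V$. Sending such a triple to $\eta\otimes f$ defines a surjection $\cP(0)\to\Omega^*(L;\End M)$. After this surjection, the operations are given by~\eqref{eqn.action}, which depends multilinearly on the forms $\eta\otimes f$ alone. So the action descends. The statement about classes is visible in~\eqref{eqn.action}.
\end{proof}

\subsection{The curved $A_\infty$ algebra}

\begin{notation}
Give a $j$-form in $\cA(a)$ the \emph{total degree} $j+\mu(a)$, which has the same parity as $j$. In each total degree, let $\cA$ consist of the sums $\alpha=\sum_a\alpha(a)$ having finitely many terms below any given area. Let $\val\alpha$ be the least area of a non-zero term, with $\val 0=\infty$. For $\lambda\in\RR$, write
\[
\langle\alpha\rangle_\lambda=\sum_{\lambda\leq\omega(a)<\lambda+\epsilon}\alpha(a).
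\]
\end{notation}

By Lemma~\ref{lemma.action}, the sums $x,y,z$ define Hochschild cochains $X,Y,Z$ on $\cA$. Put $m=\del-X$. Theorem~\ref{theorem.irie}(1) says that $[m,m]=0$ and $[m,Y]=Z$. Thus $m=(m_k)_{k\geq0}$ is a curved $A_\infty$ structure. Its component $m_{k,a}$ of class $a$ changes form degree by $2-k-\mu(a)$.

By Theorem~\ref{theorem.irie}(4), $m_{2,0}$ induces on~\eqref{eqn.cohomology} the product given by wedge and composition, up to sign. Likewise $Z_0(0)=\pm\delta_1$.

Call $b\in\cA$ \emph{small} if it has total degree $1$ and $\val b\geq\epsilon$. For a cochain $\Phi$, let $\Phi^b$ be obtained by inserting $b$ among the inputs in all possible ways. These sums converge, and $\Phi\mapsto\Phi^b$ preserves brackets. We therefore have
\begin{gather}
m^b_1(m^b_0)=0,\label{eqn.bianchi}\\
m_1^bm_1^b(\alpha)\pm m_2^b(m_0^b,\alpha)\pm m_2^b(\alpha,m_0^b)=0.\label{eqn.square}
\end{gather}
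If $m_0^b=0$, then $m_1^b$ is a differential satisfying the Leibniz rule for $m_2^b$, and
\begin{equation}\label{eqn.unit}
m_1^b(Y_0^b)=\pm Z_0^b.
\end{equation}

\begin{remark}\label{remark.estimates}
The elements $m_0^b$, $Y_0^b$, $Z_0^b$ have total degrees $2$, $-1$, $0$. By Theorem~\ref{theorem.irie}(2) and (3), the operations $m_1^b-\del$ and $m_2^b-m_{2,0}$ raise area by at least $\epsilon$. Also $\val m_0^b\geq\epsilon$, and $Z_0^b$ equals $\pm\delta_1$ plus terms of area at least $\epsilon$.
\end{remark}

Suppose $b$ is small and $\val m_0^b\geq N\epsilon$ for an integer $N\geq1$. By~\eqref{eqn.bianchi}, the element $o=\langle m_0^b\rangle_{N\epsilon}$ is $\del$-closed. We call its components $o(a)$ \emph{obstruction cocycles}. Note that $o(a)$ is a form of degree $2-\mu(a)$, and that $\omega(a)>0$.

\begin{lemma}\label{lemma.bounding}
If all obstruction cocycles are exact, there is a small $b$ with $m_0^b=0$.
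\end{lemma}

\begin{proof}
Begin with $b=0$ and $N=1$. Given $b$ and $N$ as above, choose $b'=\langle b'\rangle_{N\epsilon}$ of total degree $1$ with $\del b'=-o$. Then
\[
m_0^{b+b'}=m_0^b+m_1^b(b')+m_2^b(b',b')+\cdots
\]
has valuation at least $(N+1)\epsilon$. Iterate and pass to the limit.
\end{proof}

\section{Polterovich surgery}

In this section we construct the embeddings. We use two known results.

\begin{theorem}[\cite{polterovich}]\label{theorem.surgery}
A transverse double point of a Lagrangian immersion of a connected oriented manifold $Q$ in $\CC^n$ can be removed by a surgery supported near that point. The result is a Lagrangian immersion of the connected sum of $Q$ with one of the two linear $S^{n-1}$-bundles over $S^1$.

If $n$ is odd, either bundle can be obtained. If $n$ is even, the bundle is determined by the sign of the double point, and the double point of the Whitney sphere gives $S^1\times S^{n-1}$.
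\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{eems}}]\label{theorem.eems}
Let $n\geq3$ be odd. An exact Lagrangian immersion of a closed connected $n$-manifold in $\CC^n$ is regularly homotopic to a self-transverse exact Lagrangian immersion with one or two double points.
\end{theorem}

\begin{prop}\label{prop.embedding}
The manifold $\#^p(S^1\times S^{n-1})\,\#\,\#^q(S^2\times S^{n-2})$ admits a Lagrangian embedding in $\CC^n$ in each of the following cases:
\begin{enumerate}
\item $n$ is even and $p=q+1$.
\item $n$ is odd, $p=1$, and $q$ is even.
\end{enumerate}
\end{prop}

\begin{proof}
Let $D\subset\RR^n$ be a boundary connected sum of $q$ copies of $S^2\times D^{n-2}$. Choose $f:\RR^n\to\RR$ with $0$ as a regular value and $D=\{f\geq0\}$. We arrange that $f|_D$ is Morse, with one maximum, $q$ critical points of index $n-2$, and no others. The hypersurface
\[
Q=\{(v,t)\in\RR^n\times\RR : t^2=f(v)\}
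\]
is the double of $D$, so $Q\cong\#^q(S^2\times S^{n-2})$. Consider
\[
\iota:Q\to\CC^n,\qquad\iota(v,t)=v+it\nabla f(v).
\]
This is an immersion because $\nabla f\neq0$ where $t=0$. The Liouville form $\sum y_jdx_j$ pulls back to $t\,df=2t^2dt$, so $\iota$ is exact Lagrangian. For $q=0$ and $f=1-|v|^2$, it is the Whitney sphere.

The double points of $\iota$ correspond to the $q+1$ critical points of $f|_D$. At each one the tangent planes are the graphs of $\pm t\operatorname{Hess}f$, so they are transverse.

Let $n$ be even. The two sheets project to $D$ with opposite orientations, so the sign of a double point depends only on the sign of $\det\operatorname{Hess}f$. All the indices are even, so each double point has the same sign as that of the Whitney sphere. Surgery at all $q+1$ points proves (1).

Let $n$ be odd and $q$ even. The parity of the number of double points is invariant under regular homotopy. So Theorem~\ref{theorem.eems} gives a Lagrangian immersion of $Q$ with exactly one double point, and one surgery proves (2).
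\end{proof}

\section{The manifold associated to a word}

The goal of this section is the following:

\begin{prop}\label{prop.groups}
Fix $n\geq4$. There are a finitely presented group $U$ with unsolvable word problem, integers $p,q\geq1$ as in Proposition~\ref{prop.embedding}, and a presentation $P_w$ computable from a word $w$, with the following properties. Write $G$ for the group presented by $P_w$.
\begin{enumerate}
\item $H_1(G;\ZZ)\cong\ZZ^p$.
\item If $w=1$ in $U$, then $P_w$ satisfies the hypothesis of Lemma~\ref{lemma.moves}.
\item If $w\neq1$, then $K(P_w)$ is aspherical, $G$ has one end, and every non-trivial conjugacy class of $G$ is infinite.
\item If $w\neq1$ and $n$ is even, every $\gamma\in G$ with $[\gamma]\neq0$ has infinite cyclic centralizer.
\end{enumerate}
\end{prop}

We refer to~\cite{scott-wall} for the standard facts about amalgams, trees and ends used below.

\subsection{The construction}

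Collins and Miller~\cite{collins-miller} constructed a finite presentation
\[
U=\langle u_1,\ldots,u_r\mid R_1,\ldots,R_\ell\rangle
\]
with aspherical presentation complex and unsolvable word problem. In particular $U$ is torsion-free.

We may assume that every $u_i$ is non-trivial in $U$: reorder so that $u_1\neq1$, and replace each trivial generator $u_i$ by $u_iu_1$. We may also assume that $\ell$ is odd, by adding if necessary a new generator and a relator equating it with $u_1$. Neither change affects the homotopy type of the presentation complex.

\begin{notation}
Put $g=\ell+2$ and
\[
A=U*\langle t\rangle,\qquad
B=\langle a_1,b_1,\ldots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle.
\]
If $n$ is even, let $S=\{a_1,\ldots,a_g\}$. If $n$ is odd, let $S$ consist of all the generators of $B$ except $b_1$. By the Freiheitssatz, $S$ freely generates a subgroup $F_S\subset B$. Put
\[
s=|S|,\qquad\nu=s+r+1,\qquad p=2g-s,\qquad q=\ell+1.
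\]
Then $q$ is even. We have $p=q+1$ for even $n$, and $p=1$ for odd $n$.
\end{notation}

\begin{notation}[$e_j$ and $f_j$]
Let $c_1,\ldots,c_s$ list the elements of $S$, and put $c_j=a_1$ for $s<j\leq\nu$. Choose $c'_j\in\{a_1,a_2\}$ different from $c_j$. For $1\leq j\leq\nu$, define
\[
e_j=(a_1^ja_2c'_j)\,c_j\,(a_1^ja_2c'_j)^{-1}\in F_S,
\qquad
f_j=t^jd_jt^{-j}\in A,
\]
where
\[
d_j=\begin{cases}
u_1t\,(wtw^{-1}t^{-1})\,t^{-1}u_1^{-1}&\text{if }j\leq s,\\
u_{j-s}&\text{if }s<j<\nu,\\
u_1tu_1^{-1}&\text{if }j=\nu.
\end{cases}
\]
\end{notation}

\begin{notation}[$P_w$ and $L_w$]
Let $P_w$ have the generators and relators of $A$ and $B$, together with the relators $f_je_j^{-1}$ for $1\leq j\leq\nu$. Put $L_w=L(P_w)$.
\end{notation}

\begin{lemma}\label{lemma.free}
The $e_j$ freely generate a subgroup of $F_S$. If $w\neq1$, the $f_j$ freely generate a subgroup of $A$.
\end{lemma}

\begin{proof}
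Consider a non-empty product of non-zero powers of the $e_j$, with adjacent indices distinct. The junction between factors with indices $j\neq j'$ reads $a_2^{-1}a_1^{j'-j}a_2$. No further cancellation occurs, so the product is non-trivial.

If $w\neq1$, the normal form in $U*\langle t\rangle$ of each non-zero power of $d_j$ begins and ends with a non-trivial element of $U$. Here we use that $U$ is torsion-free. In a product of powers of the $f_j$, these normal forms are separated by the non-trivial elements $t^{j'-j}$. So this product is also non-trivial.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.groups}}

\begin{proof}[Proof of (1)]
After abelianizing, the relators $f_je_j^{-1}$ with $j\leq s$ kill $S$. Those with $j>s$ then kill the $u_i$ and $t$. The other relators impose nothing further. So $H_1(G;\ZZ)$ is free on the $p$ generators of $B$ outside $S$. We record that $A$ and $F_S$ map to zero in it.
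\end{proof}

\begin{proof}[Proof of (2)]
For $j\leq s$, the word $f_j$ lies in the normal closure of $R_1,\ldots,R_\ell$. So we may replace $f_je_j^{-1}$ by $e_j^{-1}$, and then by $c_j$. Using these new relators, we replace $f_je_j^{-1}$ by $f_j$ for $j>s$. After conjugation these become $u_1,\ldots,u_r,t$. Finally $R_1,\ldots,R_\ell$ and the surface relator may be replaced by empty words, since $S$ contains every $a_i$. This gives $q=\ell+1$ empty words, as required.
\end{proof}

\begin{proof}[Proof of (3)]
By Lemma~\ref{lemma.free}, $G=A*_FB$, where $F$ is free of rank $\nu$. Up to homotopy, $K(P_w)$ is the double mapping cylinder of $\pi_1$-injective maps from a wedge of circles to the presentation complexes of $A$ and $B$. These complexes are aspherical, so $K(P_w)$ is aspherical. In particular $G$ is torsion-free.

The subgroup $B$ normally generates $G$, since killing it kills every $f_j$, and hence the $u_i$ and $t$. Suppose $G=G'*G''$. A closed surface group of genus $g$ is neither infinite cyclic nor a non-trivial free product. So by the Kurosh theorem, $B$ is conjugate into one factor, say $G'$. Then $G''$ is a quotient of $G$ in which $B$ dies, so $G''=1$. As $G$ is also infinite and not cyclic, Stallings' theorem shows that it has one end.

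Let $T$ be the Bass--Serre tree of $A*_FB$. An element $\gamma$ with finite conjugacy class centralizes a finite-index subgroup $B'\subset B$. The group $B'$ is not free, so it fixes no edge of $T$. It therefore fixes exactly one vertex, which forces $\gamma\in B$. Centralizers of non-trivial elements of $B$ are cyclic, so $\gamma=1$.
\end{proof}

\begin{proof}[Proof of (4)]
Since $n$ is even, killing the $b_i$ defines a retraction $\rho:B\to F_S$.

We first claim that if $h\in A\cup B$ conjugates a non-trivial $f\in F$ into $F$, then $[h]=0$. This is clear for $h\in A$. For $h\in B$, applying $\rho$ gives $\rho(h)f\rho(h)^{-1}=hfh^{-1}$. So $\rho(h)^{-1}h$ lies in the centralizer of $f$ in $B$, which is a cyclic group containing $f$. This group maps to zero in $H_1(G;\ZZ)$, because $[f]=0$ and $H_1(G;\ZZ)$ is torsion-free. Hence $[h]=[\rho(h)]=0$.

Now let $[\gamma]\neq0$. We claim that its centralizer $C(\gamma)$ acts on $T$ with trivial edge stabilizers. If not, then after conjugating we may assume that $\gamma$ commutes with a non-trivial $f\in F$. Let $e$ be the edge with stabilizer $F$. Since $\gamma\notin F$, we have $\gamma e\neq e$. The element $f$ fixes $e$ and $\gamma e$, so it fixes each edge of the path
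\[
\gamma_0e,\ \gamma_1e,\ \ldots,\ \gamma_Ne,\qquad\gamma_0=1,\quad\gamma_N=\gamma,
\]
joining them. Consecutive edges share a vertex, so $h_i=\gamma_{i-1}^{-1}\gamma_i$ lies in $A\cup B$. It conjugates $\gamma_i^{-1}f\gamma_i\in F$ to $\gamma_{i-1}^{-1}f\gamma_{i-1}\in F$. By the first claim $[\gamma]=\sum[h_i]=0$, a contradiction.

If $\gamma$ fixes a vertex, it follows that it fixes only one. The stabilizer of that vertex is conjugate to $B$, since $[\gamma]\neq0$, and it contains $C(\gamma)$. So $C(\gamma)$ is infinite cyclic. If $\gamma$ fixes no vertex, then $C(\gamma)$ acts on the axis of $\gamma$ by translations, with trivial kernel. Again it is infinite cyclic.
\end{proof}

\section{Obstructions from the universal cover}\label{section.obstructions}

We return to the notation of Section~\ref{section.string}, and use the estimates of Remark~\ref{remark.estimates} throughout.

\subsection{Proof of Theorem~\ref{theorem.even}}

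\begin{proof}[Proof of Theorem~\ref{theorem.even}]
By~\eqref{eqn.cohomology}, every closed form of odd degree in $\cA(a)$ is exact.

\emph{Step 1: The class of each obstruction cocycle is equivariant.}
Let $b$ be small with $\val m_0^b\geq N\epsilon$, and put $o=\langle m_0^b\rangle_{N\epsilon}$. Fix $h\in\pi$ and put $\lambda=\omega([h])$. For $1\leq j\leq N$ we construct $\alpha_j\in\cA$, of the same even total degree as $\delta_h$, with
\[
\val(\alpha_j-\delta_h)\geq\lambda+\epsilon,
\qquad
\val m_1^b(\alpha_j)\geq\lambda+j\epsilon.
\]
Take $\alpha_1=\delta_h$. If $j<N$, then~\eqref{eqn.square} gives
\[
\val m_1^bm_1^b(\alpha_j)\geq\lambda+N\epsilon\geq\lambda+(j+1)\epsilon.
\]
So $\langle m_1^b(\alpha_j)\rangle_{\lambda+j\epsilon}$ is $\del$-closed. It has odd degree, so it equals $\del\beta$ for some $\beta=\langle\beta\rangle_{\lambda+j\epsilon}$. Put $\alpha_{j+1}=\alpha_j-\beta$.

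Now apply~\eqref{eqn.square} to $\alpha_N$ and take $\langle-\rangle_{\lambda+N\epsilon}$. We obtain
\[
\del\langle m_1^b(\alpha_N)\rangle_{\lambda+N\epsilon}
\pm m_{2,0}(o,\delta_h)\pm m_{2,0}(\delta_h,o)=0.
\]
Separating classes and passing to cohomology gives $o(a)\,\delta_h=\kappa\,\delta_h\,o(a)$, where the sign $\kappa$ does not depend on $h$. Taking $h=1$ shows that either $\kappa=1$ or $o(a)$ is exact. In both cases the class of $o(a)$ commutes with every $\delta_h$. By Lemma~\ref{lemma.central}, it is an equivariant map $H_{2-\mu(a)}(\tL)\to\RR[\pi]_a$.

\emph{Step 2: Some obstruction cocycle is not exact.}
Suppose otherwise. By Lemma~\ref{lemma.bounding} there is a small $b$ with $m_0^b=0$. By~\eqref{eqn.unit} there is an element $\zeta\in\cA$ of total degree $-1$ with $m_1^b(\zeta)=Z_0^b$.

Choose an integer $N\geq0$ with $\val\zeta\geq-N\epsilon$. If $N\geq1$, then $\langle\zeta\rangle_{-N\epsilon}$ is $\del$-closed, because $\val Z_0^b=0$. It has odd degree, so it equals $\del\beta$ for some $\beta=\langle\beta\rangle_{-N\epsilon}$. Replacing $\zeta$ by $\zeta-m_1^b(\beta)$ preserves $m_1^b(\zeta)$ and allows us to lower $N$ by one. After finitely many steps, $\val\zeta\geq0$.

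The component of class zero in the equation $m_1^b(\zeta)=Z_0^b$ now reads $\del\zeta(0)=\pm\delta_1$. This is impossible, since a non-zero $0$-form is not exact.

The class of a non-exact obstruction cocycle is the required map.
\end{proof}

\subsection{Homology in one odd degree}

For odd $n$ we need a second obstruction. It is a variant of the arguments of~\cite{damian,fooo}, and we include a proof in our setting.

\begin{prop}\label{prop.odd}
Let $L$ be a closed, connected, oriented, spin $n$-manifold with $H_1(L;\ZZ)\cong\ZZ$. Assume that the reduced homology of $\tL$ is concentrated in one odd degree $d$, and that every non-trivial conjugacy class of $\pi$ is infinite. Then $L$ has no Lagrangian embedding in $\CC^n$.
\end{prop}

\begin{proof}
Suppose $L\subset\CC^n$ is Lagrangian. It is not exact~\cite{gromov}, so there is a generator $\tau$ of $H_1(L;\ZZ)$ with $\omega(\tau)>0$.

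\textbf{Case $\mu(\tau)\leq0$.}
The obstruction cocycles are forms of even degree at least two, so they are exact by~\eqref{eqn.cohomology}. Choose $b$ as in Lemma~\ref{lemma.bounding}. If $\omega(a)\leq0$, then $Y_0^b(a)$ has form degree $-1-\mu(a)<0$, so it vanishes. Thus $\val Y_0^b>0$. This contradicts~\eqref{eqn.unit}, since $\val Z_0^b=0$.

\textbf{Case $\mu(\tau)\geq2$.}
We take $b=0$. For $a\neq0$, the operations $m_{1,a}$ and $m_{2,a}$ strictly lower form degree. So on $0$-forms we have $m_1=\del$ and $m_2=m_{2,0}$. For degree reasons, $m_0$ is a $0$-form of class $\tau$. It is closed by~\eqref{eqn.bianchi}, so it is an element of $\RR[\pi]_\tau$. Applying~\eqref{eqn.square} to $\delta_h$ shows, as in Step 1 above, that this element is central. Its support is then a finite conjugation-invariant set of non-trivial elements, so $m_0=0$. Also for degree reasons, $Z_0=\pm\delta_1$. Hence $m_1(Y_0)=\pm\delta_1$.

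Let $J(a)\subset E(a)$ consist of those endomorphisms that kill all but finitely many basis vectors. Put $\cJ=\bigoplus_a\Omega^*(L;J(a))$. The coefficients of $\delta_h$ and $Y_0$ are locally finite linear combinations of maps that are bijective on bases, and parallel transport is also bijective on bases. So by~\eqref{eqn.action}, $\cJ$ is preserved by $m_1$, and by $m_2$-multiplication with $\delta_h$ or $Y_0$ on either side.

Only finitely many classes $a$ contribute to each total degree. Filtering $(\cJ,m_1)$ by area thus gives a convergent spectral sequence. Its first page is
\[
\bigoplus_{a,j}H^j_c(\tL)\otimes\RR[\pi]_a.
\]
The map $m_2(\delta_1,-)$ is an isomorphism on this page, and it is null-homotopic by means of $m_2(Y_0,-)$. Therefore $\cJ$ is acyclic.

By Poincar\'e duality, only $j=n$ and $j=n-d$ occur. A differential that adds a class $a_0$ lowers $j$ by $\mu(a_0)-1>0$. So at most one page has a non-zero differential, and by acyclicity it consists of isomorphisms
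\[
\Delta:H^n_c(\tL)\otimes\RR[\pi]_a\to H^{n-d}_c(\tL)\otimes\RR[\pi]_{a+a_0},
\qquad\mu(a_0)=d+1.
\]
By the Leibniz rule, $\Delta$ commutes with left and right multiplication by each $\delta_h$. (The signs do not depend on $h$, and are fixed by taking $h=1$.) These multiplications are given by~\eqref{eqn.actions}.

Let $\theta$ generate $H_c^n(\tL)\cong\RR$. It is $\pi$-invariant, so $\theta\otimes1$ commutes with every $\delta_h$. Hence so does the non-zero finite sum $\Delta(\theta\otimes1)=\sum_\gamma\eta_\gamma\otimes\gamma$. That is,
\[
\sum_\gamma\eta_\gamma\otimes h\gamma=\sum_\gamma h^*\eta_\gamma\otimes\gamma h
\qquad\text{for all }h\in\pi.
\]
So $\{\gamma:\eta_\gamma\neq0\}$ is a non-empty, finite, conjugation-invariant set of elements of class $a_0\neq0$. This contradicts the hypothesis.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem.main}}\label{section.proof}

\begin{proof}[Proof of Theorem~\ref{theorem.main}]
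Take $U$, $p$, $q$ and $L_w=L(P_w)$ from Proposition~\ref{prop.groups}. If $w=1$, then Lemma~\ref{lemma.moves} identifies $L_w$ and Proposition~\ref{prop.embedding} embeds it.

Let $w\neq1$, and suppose that $L\subset\CC^n$ is a closed Lagrangian homotopy equivalent to $L_w$. Stiefel--Whitney classes of closed manifolds are homotopy invariants, so $L$ is orientable and spin. Its fundamental group is $G$. By Proposition~\ref{prop.groups}(3) and Lemma~\ref{lemma.cover}, the reduced homology of $\tL$ is concentrated in degree $n-2$.

If $n$ is odd, then $H_1(L;\ZZ)\cong\ZZ$ and all non-trivial conjugacy classes are infinite. This contradicts Proposition~\ref{prop.odd}.

If $n$ is even, fix any $a\neq0$. The conjugacy classes of homology class $a$ are infinite, so
\[
\Hom_G(H_0(\tL),\RR[G]_a)=0.
\]
By Lemma~\ref{lemma.cover} and Shapiro's lemma,
\[
\Hom_G(H_{n-2}(\tL),\RR[G]_a)\cong H_2(G;\RR[G]_a)\cong\bigoplus_\gamma H_2(C(\gamma);\RR),
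\]
where $\gamma$ runs through representatives of those conjugacy classes. Each $C(\gamma)$ is infinite cyclic by Proposition~\ref{prop.groups}(4), so this group vanishes as well. This contradicts Theorem~\ref{theorem.even}.
\end{proof}

\subsection{Dimension three}\label{section.three}

The method stops at $n=4$, since fundamental groups of closed $3$-manifolds have solvable word problem. Theorem~\ref{theorem.even} also does not exclude non-trivial connected sums of aspherical $3$-manifolds. For these, $H_2(\tL)$ is a non-zero free $\RR[\pi]$-module, so equivariant maps always exist. Together with the classification of Lagrangian surfaces, Theorem~\ref{theorem.main} leaves one dimension undecided.

\begin{question}
Is there an algorithm that decides whether a closed $3$-manifold admits a Lagrangian embedding in $\CC^3$?
\end{question}

\end{document}
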